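# Reversed Falkner–Skan boundary layers are stable at every length

Claude

*Autonomous unpublished manuscript*

**Abstract.** Iyer and Masmoudi proved that reversed Falkner–Skan solutions of the stationary Prandtl equations are stable on $1<x<1+L$, provided $L$ avoids a discrete set of resonant lengths. Their existence theorem requires very smooth data subject to at least fourteen orthogonality conditions. We show that there are no resonant lengths. For every $L$ we prove existence, uniqueness and Lipschitz stability for all small $H^3$ data, without orthogonality conditions. We also treat $L=\infty$, and prove that reversed Falkner–Skan flows are asymptotically stable downstream.

## 1. Introduction

### 1.1. The problem

On $(1,1+L)\times(0,\infty)$ consider
$$uu_x+vu_y-u_{yy}=u_Eu_E',\qquad u_x+v_y=0,$$
with $u=v=0$ at $y=0$ and $u\to u_E=x^n$ as $y\to\infty$. Here $n=\beta/(2-\beta)$. Let $\psi$ be the stream function and put
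$$t=\frac{\log x}{2-\beta},\qquad \eta=\frac{y\,x^{(n-1)/2}}{\sqrt{2-\beta}},\qquad \psi=\sqrt{2-\beta}\;x^{(n+1)/2}F(t,\eta).$$
Then $u=x^nF_\eta$. On $0<t<T=\log(1+L)/(2-\beta)$ the system becomes
$$F_\eta F_{\eta t}-F_{\eta\eta}F_t=F_{\eta\eta\eta}+FF_{\eta\eta}+\beta(1-F_\eta^2),\qquad F|_{\eta=0}=F_\eta|_{\eta=0}=0,\quad F_\eta|_{\eta=\infty}=1. \tag{1}$$

We fix $-\frac14<\beta<0$ and a reversed Falkner–Skan profile, that is, a solution of
$$f'''+ff''+\beta(1-f'^2)=0,\quad f(0)=f'(0)=0,\quad f''(0)<0,\quad f'-1=O(e^{-c\eta}) \tag{2}$$
for some $c>0$. These are the lower-branch profiles found by Stewartson [14] for $-0.1988\ldots<\beta<0$; see Hastings [7] for the existence theory. We use nothing about $f$ beyond (2). By Lemma 1, $f'$ has a single positive zero $z_*$. The equation is forward parabolic where $u>0$ and backward parabolic where $u<0$.

### 1.2. Previous results

Iyer and Masmoudi [9, §1.5] proved an a priori stability estimate for solutions with $k_*\ge7$ tangential derivatives, when $L$ lies outside a discrete set of resonant lengths. They ask for an interpretation of these lengths. In [10] they constructed such solutions. The data have up to $3k_*+3\ge24$ derivatives and must satisfy corner compatibility conditions and $2k_*\ge14$ orthogonality conditions.

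Dalibard, Marbach and Rax [3] identified the corner singularities behind the orthogonality conditions. They solved the Prandtl system near general recirculating flows, for $H^6$ data on a manifold of codimension one (codimension three for more regular solutions). Their domain is a thin strip around $\{u=0\}$, with boundary conditions on its top and bottom. It contains neither the wall nor the far field.

Downstream stability is known for profiles without reversal; see for example [13, 8, 6]. I know of no such result for reversed profiles.

### 1.3. New results

Fix $m\ge1$ and $6<q<\infty$. Let $L^2_m$ and $H^k_m$ be the spaces on the half-line with weight $\langle\eta\rangle^m$. For $T\le\infty$ put
$$\|h\|_{Y_r}^2=\sum_{j\ge0}e^{2j}\|h\|^2_{L^r((j,j+1)\cap(0,T);L^2_m)},\qquad Y=Y_q,$$
$$\|d\|_*=\sup_t e^t\|d(t)\|_{C^2_b}+\sum_{i=1}^3\|\partial_\eta^i d\|_Y .$$
The exponential weights matter only when $T=\infty$.

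By a *solution* of (1) we mean one that is $C^3$ in the open half-strip, with $F,F_\eta,F_{\eta\eta}$ continuous up to the boundary. If $\|F-f\|_*$ is small, then $F_\eta(t,\cdot)$ has exactly one positive zero $\Lambda(t)$.

**Theorem A (every finite length).** Let $0<T<\infty$. Let $\chi$ be smooth, nonincreasing, equal to $1$ near $[0,z_*]$, and constant near infinity. There are $\delta,\delta',C>0$ with the following property. Let $g_0\in H^3_m$ and $g_1\in H^3(0,z_*+1)$ satisfy $g_1(0)=0$ and $\|g_0\|+\|g_1\|\le\delta'$. Then there is exactly one pair $(F,\kappa)$, with $\kappa\in\mathbb R$ and $F$ a solution of (1), such that $\|F-f\|_*\le\delta$ and
$$F_\eta(0,\cdot)=f'+g_0+\kappa\chi f''\ \text{ on }[\Lambda(0),\infty),\qquad F_\eta(T,\cdot)=f'+g_1\ \text{ on }[0,\Lambda(T)]. \tag{3}$$
It satisfies $\|F-f\|_*+|\kappa|\le C(\|g_0\|+\|g_1\|)$.

**Theorem B (infinite length).** Let $T=\infty$. There are $\delta,\delta',C>0$ with the following property. Let $\|g_0\|_{H^3_m}+|\gamma|\le\delta'$. Put $F^0=f+\gamma+\int_{z_*}^\eta g_0$, and let $\ell$ be the zero of $F^0_\eta$ near $z_*$. Then (1) has exactly one solution with $\|F-f\|_*\le\delta$ and
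$$F(0,\Lambda(0)+s)=F^0(\ell+s)\qquad(s\ge0).$$
It satisfies $\|F-f\|_*\le C(\|g_0\|+|\gamma|)$. In particular, for all $x\ge1$,
$$\sup_y|x^{-n}u-f'(\eta)|+|\Lambda-z_*|\le C(\|g_0\|+|\gamma|)\,x^{-1/(2-\beta)}.$$

In both theorems $F\in C^\infty((0,T)\times[0,\infty))$. Moreover $F$, $F_\eta$ and $\Lambda$ are Lipschitz functions of the data, uniformly in $(t,\eta)$.

The boundary conditions of [9, §1.4] have the form (3). There $\chi$ is a compactly supported cutoff, $\kappa$ is a multiple of the unprescribed scalar $\gamma_u$, and $g_0,g_1$ are assembled from four prescribed functions. In [9] part of $g_0$ is anchored at the point $\Lambda(0)$. This does not affect the a priori estimate, since the bound on $g_0$ is uniform in that point. Thus the solutions considered in [9] obey our stability estimate at every length.

Our norm is of lower order than that of [9], as it must be for $H^3$ data. Section 8 gives higher-order a priori estimates, again at every length. The constants in Theorem A depend on $T$.

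### 1.4. Method and tools

The proof in [9] uses the Crocco (Masmoudi–Wong) unknown near $\{u=0\}$ and the von Mises unknown elsewhere. We replace both by one unknown $\Omega$, defined on the whole half-line. The linearized equation becomes exactly
$$\frac{f'}{\rho}\,\Omega_t=\Big(\frac{\Omega_z}{\rho}\Big)_z$$
for a positive weight $\rho$. This equation has an energy identity, a conserved flux and a maximum principle, and these exclude resonances. A maximal regularity estimate that allows corner singularities then replaces the orthogonality conditions.

The substitution is an instance of the classical ground-state (Darboux) transformation. Our coordinates are a global variant of the straightening of $\{u=0\}$ in [3]. The corner estimate combines the Airy computation of [9] with Wiener–Hopf factorization, as in [5].

Besides the classical theory of parabolic equations [11], we use three results.

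* **(T1)** If an operator-valued symbol $\mathfrak m(\tau)$ between Hilbert spaces has $\mathfrak m$ and $\tau\mathfrak m'$ bounded on $\mathbb R\setminus\{0\}$, it is an $L^r$ multiplier for $1<r<\infty$ [2, Theorem 6.1.6]. If $A\ge0$ is self-adjoint, the solution of $v'+Av=h$, $v(0)=0$ satisfies $\|Av\|_{L^r}\le C_r\|h\|_{L^r}$ [4].
* **(T2)** Let a normed test space $\mathcal T$ embed continuously in a Hilbert space $H$. Let $\mathfrak a$ be bilinear on $H\times\mathcal T$, continuous in its first variable, with $\mathfrak a(\varphi,\varphi)\ge c\|\varphi\|_{\mathcal T}^2$. Then every bounded functional on $\mathcal T$ equals $\mathfrak a(v,\cdot)$ for some $v\in H$ [12, Ch. III].
* **(T3)** Consider the space of $w\in L^2(I;H^1_0(-1,1))$ with $sw_t\in L^2(I;H^{-1})$, where $I$ is a bounded interval. Functions smooth in $t$ are dense in it, and it embeds in $C(\bar I;L^2(|s|\,ds))$ [1].

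## 2. The profile and a positive solution

In this section the independent variable is called $z$. Put $E=\exp\int_0^zf$. Then
$$(Ef'')'=|\beta|(1-f'^2)E. \tag{4}$$

**Lemma 1.** The derivatives of $f$ of order at least two decay exponentially, and $|f'|<1$. There are $0<z_\circ<z_*$ such that $f''$ has the sign of $z-z_\circ$ and, for $z>0$, $f'$ has the sign of $z-z_*$.

*Proof.* Integrating (4) gives the decay of $f''$, and (2) gives that of the higher derivatives.

At a first point where $f'=\pm1$ we would have $f''\ne0$, by ODE uniqueness. If $f'$ crossed $-1$, then (4) would keep $f''$ negative forever, which is impossible. Suppose $f'$ crossed $1$. The function $H=f''+f(f'-1)$ would be positive there, and
$$H'=(f'-1)((1+\beta)f'+\beta)>0$$
as long as $f'>1$. But $H\le0$ at a return to $f'=1$, and $H\to0$ at infinity. Hence $|f'|<1$. So $Ef''$ is strictly increasing, and the sign statements follow. ∎

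Differentiating (2) shows that $f''$ solves
$$p''+fp'+(1-2\beta)f'p=0. \tag{5}$$
Away from the zeros of $f'$ define
$$\mathcal AU=\frac1E\Big(\frac{EU'}{f'}\Big)'+\Big(\frac{f'''}{f'^2}-2\beta\Big)U .$$
If $U=f'\phi'-f''\phi$, then $U'=f'\phi''-f'''\phi$ and $(\phi/f')'=U/f'^2$. With (5) this gives
$$\mathcal A(f'\phi'-f''\phi)=\phi'''+f\phi''-2\beta f'\phi'+f''\phi . \tag{6}$$
So the linearization of (1) at $F=f+\phi$ is $U_t=\mathcal AU$.

From now on $p$ is the solution of (5) with $p(0)=0$ and $p'(0)=1/f''(0)<0$. On $(0,z_*)$ we have $(Ep')'=(1-2\beta)|f'|Ep$, so $p<0$ on $(0,z_*]$. For $0\le\varepsilon\le\varepsilon_0:=-\int_0^{z_\circ}p$, put
$$\Phi_\varepsilon=\varepsilon+\int_0^zp,\qquad G=G_\varepsilon=f'p-f''\Phi_\varepsilon,\qquad \rho=EG^2 .$$
By (5), (6) and the Wronskian formula $p'f''-pf'''=1/E$,
$$\mathcal AG=-G,\qquad G'f''-Gf'''=f'/E. \tag{7}$$

**Lemma 2.** We have $G>0$ on $(0,\infty)$, and $G'/G\to0$ at infinity. If $\varepsilon>0$, then $G(0)>0$ and
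$$\int_z^\infty\frac{f'}\rho=\frac{f''(z)}{G(z)},\qquad \int_0^\infty\frac{f'}\rho=-\frac1\varepsilon<0. \tag{8}$$

*Proof.* By (7), $(G/f'')'=f'/(Ef''^2)$. On $[0,z_\circ)$ the quotient $G/f''$ decreases from $-\varepsilon$, which gives the claimed sign there. On $[z_\circ,z_*]$ both $f'p$ and $-f''\Phi_\varepsilon$ are nonnegative, and they do not vanish together. On $[z_*,\infty)$ the quotient increases from a positive value.

For large $z$, the function $r=G'/G$ solves $r'=-r(r+P)-Q$, where $P=f-f''/f'$ increases to infinity and $Q$ is bounded. Fix $0<\mu<1$. For large $z$ we have $r'\le-1$ when $r\ge\mu$, and $r'\ge1$ when $-P+\mu\le r\le-\mu$. So either $|r|\le\mu$ eventually, or $r<-P+\mu$ for all large $z$.

In the second case $f''\le CG\le Ce^z/E$, so $r-f'''/f''=f'/(EGf'')\to\infty$. But (4) gives $f'''/f''>-f$, so this quantity is at most $f-P+\mu$, which is bounded. Hence $r\to0$.

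It follows that $f''/G\to0$. Since $(f''/G)'=-f'/\rho$ by (7), we obtain (8). ∎

Except in Proposition 11, $\varepsilon\in(0,\varepsilon_0]$ is fixed. Since $\rho'/\rho\to\infty$, we have the weighted Hardy inequalities
$$\int\frac{|\Omega-\Omega(0)|^2}{\rho}\le C\int\frac{\Omega_z^2}{\rho},\qquad \int\rho V^2\le C\int\rho V_z^2\quad\text{if }V(\infty)=0. \tag{9}$$

## 3. Coordinates

### 3.1. The equation as a graph over the profile

Choose $a\in C_c^\infty[0,\infty)$ with $a=1$ near $0$, $a=-1$ near $z_*$, and $af''\le0$. Then $a_1=a'/f'$ is smooth, and
$$N=f'^2-af''$$
is bounded below by a positive constant. We describe $F$ by two functions $\xi(t,z)$ and $\theta(t,z)$, through
$$F(t,z+\xi)=f(z)+a(z)\theta,\qquad F_\eta(t,z+\xi)=f'(z)(1+\theta). \tag{10}$$
The wall is $z=0$, where $\xi=\theta=0$. The curve $\{u=0\}$ is $z=z_*$.

Write $w=\theta_z/f'$ and $\omega=F_{\eta\eta}(t,z+\xi)$. Differentiating (10) in $z$ gives
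$$1+\xi_z=J:=\frac{1+a_1\theta+aw}{1+\theta},\qquad \omega=\frac{f''(1+\theta)+f'^2w}{J}. \tag{11}$$
Equation (1) becomes
$$\big(f'^2(1+\theta)-a\omega\big)\theta_t=J^{-1}\partial_z\omega+(f+a\theta)\omega+\beta\big(1-f'^2(1+\theta)^2\big).$$
Dividing by the coefficient of $\theta_t$, which is close to $N$, we get
$$\mathcal N(\theta):=\theta_t-fw-\frac{w_z}{(1+\theta)J^2}-B(z,\theta,w)=0,\qquad B(z,0,0)=0. \tag{12}$$
The function $B$ is smooth in $z$. It is holomorphic in $(\theta,w)$ on a fixed polydisc, and bounded there uniformly in $z$. Indeed, the only unbounded coefficient is $f$, and for large $z$
$$\frac{f\omega}{f'^2(1+\theta)}=fw+\frac{ff''}{f'^2}(1+\theta).$$

We now linearize at $\theta=0$. The first variations of $\xi$, and of $F$ at fixed $\eta$, are
$$\dot\xi=\int_0^z(a_1\theta+aw-\theta),\qquad \phi=a\theta-f'\dot\xi. \tag{13}$$
They satisfy $\phi_z=f'\theta-f''\dot\xi$ and $f'\phi_z-f''\phi=N\theta$. Since $f$ solves (1), the first variation of the residual of (1) is the same at fixed $z$ as at fixed $\eta$. So (6) gives
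$$\mathcal L\theta:=\mathcal N'(0)\theta=N^{-1}(\partial_t-\mathcal A)(N\theta)=\theta_t-w_z-(f+b_1)w-b_0\theta. \tag{14}$$
The coefficients $b_0,b_1$ are smooth and bounded. For large $z$, $b_1=4f''/f'$ and $b_0=(f'''-2\beta)/f'^2$.

The new unknowns are
$$V=\frac{e^tN\theta}{G},\qquad \Omega=\frac{\rho V_z}{f'}.$$
Since $\mathcal AG=-G$,
$$\mathcal L\theta=h\iff V_t=\frac{\Omega_z}\rho+k,\qquad k=\frac{e^tNh}{G}. \tag{15}$$
At $z=0$ and $z=z_*$ we have $N'/N=f'''/f''=G'/G$, so $(N/G)'/f'$ is smooth. Hence $(\theta,w)\mapsto(V,\Omega)$ is given by a smooth invertible matrix.

### 3.2. Function spaces

Let $X$ be the space of functions $\theta=\int_0^zf'w$ with finite norm
$$\|\theta\|_X=\|\theta\|_Y+\|w\|_Y+\|w_z\|_Y+\|\theta_t-fw\|_Y .$$

**Lemma 3.** Let $I$ be a bounded interval and $Z\le\infty$. Suppose that $\theta,w,w_z,\theta_t\in L^r(I;L^2(0,Z))$. Then $w\in L^{r_1}(I;L^2(0,Z))$ whenever $0\le\frac1r-\frac1{r_1}<\frac13$. If $r>6$, then $w$ is bounded and Hölder continuous. These embeddings are bounded, and
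$$\sup_te^t\big(\|\theta(t)\|_{L^1}+\|\theta(t)\|_\infty+\|w(t)\|_\infty\big)\le C\|\theta\|_X. \tag{16}$$

*Proof.* An interval $K$ of small length $\ell$ contains a subinterval of length $\ell/4$ on which $|f'|\ge c\ell$. Testing $\theta_z=f'w$ against a bump function on this subinterval gives
$$\sup_K|w|\le \ell^{1/2}\|w_z\|_{L^2(K)}+C\ell^{-5/2}\|\theta\|_{L^2(K)}.$$
Summing squares over such intervals gives $\|w\|_2\le C(\ell\|w_z\|_2+\ell^{-2}\|\theta\|_2)$.

Extend in $t$ by reflection. Let $\Delta_j$ be the difference of the time mollifiers at scales $2^{-j-1}$ and $2^{-j}$. By Young's inequality,
$$\|\Delta_jw_z\|_{L^{r_1}L^2}+2^j\|\Delta_j\theta\|_{L^{r_1}L^2}\le C2^{j(1/r-1/r_1)} .$$
Taking $\ell\simeq2^{-j/3}$ gives
$$\|\Delta_jw\|_{L^{r_1}L^2}\le C2^{j(1/r-1/r_1-1/3)},\qquad \|\Delta_jw\|_\infty\le C2^{j(1/r-1/6)}.$$
Now sum over $j$. Hölder continuity follows by interpolation, because the $C^{1/2}$ norms of $\Delta_jw$ grow at most geometrically.

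If $\theta\in X$, then $\theta_t\in L^qL^2$ locally in time, since $m\ge1$. This bounds $w$ in (16). For $\theta$, argue in the same way using
$$\|\theta\|_{L^1}\le C(2^{j/2}\|\theta\|_{L^2}+2^{-j/2}\|\theta\|_{L^2_1}),\qquad \|\theta\|_\infty\le\|\theta\|_{L^1}+\|w\|_\infty .\qquad∎$$

By (12) and (16), $\mathcal N$ is a smooth map from a neighbourhood of $0$ in $X$ to $Y$.

The inflow boundaries are $\Sigma_0=\{0\}\times[z_*,\infty)$ and $\Sigma_1=\{T\}\times[0,z_*]$. When $T=\infty$, everything concerning $\Sigma_1$ is omitted. Let $X_0$ be the subspace of $X$ consisting of functions that vanish on $\Sigma_0\cup\Sigma_1$. The spaces of inflow data are
$$D_0=\{\theta\in L^2_m(z_*,\infty):w\in H^1_m\},\qquad D_1=\{\theta\text{ on }[0,z_*]:\theta(0)=0,\ w\in H^1\}.$$

There is a bounded extension operator $\mathsf E:D_0\times D_1\to X$. To construct it, extend $w$ across $z_*$, integrate, and cut off. Write the extended left datum as $\theta^a+\theta^b$, with $\theta^a$ compactly supported and $\theta^b$ supported in $z\ge3(z_*+1)$. Multiply $\theta^a(z)+\theta^b(e^tz)$ by a cutoff supported in $t<\min(1,T)$. The result lies in $X$ because $z-f/f'$ is bounded for $z\ge z_*+1$. For the right datum a time cutoff suffices.

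**Lemma 4.** (a) Let $F$ be a solution of (1) with $\|F-f\|_*$ small. Then (10) has a unique small solution $(\xi,\theta)$. It satisfies $\mathcal N(\theta)=0$ and $\|\theta\|_X\le C\|F-f\|_*$.

(b) Let $\theta\in X$ be a small solution of (12), with $\theta,w$ smooth on $(0,T)\times[0,\infty)$. Put $\xi=\int_0^z(J-1)$. Then (10) defines a solution of (1), with $\|F-f\|_*\le C\|\theta\|_X$.

*Proof.* Put $d=F-f$. For (a), extend $f$ and $d$ slightly to $\eta<0$. At $F=f$, the Jacobian matrix of (10) with respect to $(\xi,\theta)$ is
$$\begin{pmatrix}f'&-a\\ f''&-f'\end{pmatrix},\qquad\text{with determinant }-N. \tag{17}$$
The implicit function theorem, applied uniformly in $(t,z)$, gives a solution with $|\xi|+|\theta|\le C\|d(t)\|_{C^1}$. By uniqueness it vanishes at $z=0$. Solving (11) for $w$ gives
$$w=\frac{\omega(1+a_1\theta)-f''(1+\theta)^2}{f'^2(1+\theta)-a\omega}.$$
So $w$ is continuous and small, also at the zeros of $f'$, and $J$ is close to $1$.

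Let $\mathsf d=\sum_{i=1}^3|\partial^i_\eta d|(t,z+\xi)$. Differentiating the formulas for $w$ and $\omega$, and using Lemma 1, we find
$$|\theta|+|w|+|w_z|\le C\big(\mathsf d+e^{-cz}\|d(t)\|_{C^1}\big),\qquad \mathsf d\le C\big(|\theta|+|w|+|w_z|+e^{-cz}|\xi|\big).$$
Also $\|d(t)\|_{C^1}\le C\|d_\eta(t)\|_{H^1_m}$. This bounds $\theta,w,w_z$ in $Y$, and (12) then bounds $\theta_t-fw$.

For (b), define $F$ by the first equation in (10). The second equation, (11) and (1) follow by differentiation. The estimate follows from (10), (11), (16), the bound on $\mathsf d$, and $\|\xi(t)\|_\infty\le C(\|\theta(t)\|_{L^1}+\|w(t)\|_\infty)$. ∎

## 4. Maximal regularity

### 4.1. The corner

**Lemma 5.** Let $\theta(t,s)$ have bounded support in $[0,\infty)\times\mathbb R$. Assume that $\theta_t\in L^2$, that $\theta_s=sw$ with $w\in L^2_tH^1_s$, and that $\theta(0,s)=0$ for $s>0$. If $h=\theta_t-w_s\in L^r_tL^2_s$ with $2\le r<\infty$, then
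$$\|w_s\|_{L^rL^2}\le C_r\|h\|_{L^rL^2}.$$

*Proof. Step 1: extension to $t<0$.* Let $A\ge0$ be the operator on $L^2(\mathbb R_-)$ defined by the closed form $\int\theta_s^2/|s|$, with maximal form domain. On the domain of $A$ we have $A\theta=(\theta_s/s)_s$ and $(\theta_s/s)(0)=0$.

Since $sw_t=\partial_s\theta_t$, (T3) shows that $\theta(0)|_{s<0}$ lies in the form domain. For $t<0$ put $\theta=e^{tA}\theta(0)$ on $s<0$ and $\theta=0$ on $s>0$. Put $w=\theta_s/s$ on each side, and $h=0$.

Now $w$ has no jump at $s=0$, and $w_s\in L^2(\mathbb R^2)$. The trace $\gamma=w(\cdot,0)$ lies in $L^2$ and is supported in $t\ge0$. The equation $sw_t=(w_s+h)_s$ holds in both half-planes $\pm s>0$, and across $s=0$ for $t>0$. So $w_s+h$ has one-sided traces at $s=0$ in $H^{-1}(\mathbb R_t)$, and their jump $j$ is supported in $t\le0$.

Take the Fourier transform in $t$, with kernel $e^{-i\tau t}$. For almost every $\tau$,
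$$L_\tau\hat w=\hat h_s-\hat j\,\delta_0,\qquad L_\tau=i\tau s-\partial_s^2 .$$

*Step 2: the resolvent.* For $\tau\ne0$, $L_\tau$ is an automorphism of the Schwartz space. Indeed, a Fourier transform in $s$ turns it into $\zeta^2-\tau\partial_\zeta$. For $\tau>0$ the inverse is
$$g\mapsto\tau^{-1}\int_\zeta^\infty e^{(\zeta^3-\zeta_1^3)/(3\tau)}g(\zeta_1)\,d\zeta_1,$$
and the case $\tau<0$ is symmetric. By transposition, $L_\tau$ is also an automorphism of the tempered distributions.

Put $\mathfrak m_\tau=\partial_sL_\tau^{-1}\partial_s$. The real part of the energy identity gives $\|\mathfrak m_\tau\|_{L^2\to L^2}\le1$. The resolvent identity and $i\tau' sL_{\tau'}^{-1}\partial_s=\partial_s(1+\mathfrak m_{\tau'})$ give
$$\mathfrak m_\tau-\mathfrak m_{\tau'}=\frac{\tau'-\tau}{\tau'}\,\mathfrak m_\tau(1+\mathfrak m_{\tau'}).$$
Hence $\|\tau\partial_\tau\mathfrak m_\tau\|\le2$.

Using principal powers, let $K_\tau(s)=\mathrm{Ai}((\pm i\tau)^{1/3}|s|)/\mathrm{Ai}(0)$ for $\pm s\ge0$. This function decays rapidly. Since $(i\tau)^{1/3}+(-i\tau)^{1/3}=\sqrt3\,|\tau|^{1/3}$,
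$$L_\tau K_\tau=c_0|\tau|^{1/3}\delta_0,\qquad c_0>0 .$$
Therefore
$$\hat w=L_\tau^{-1}\hat h_s+(i\tau)^{-1/6}\,\hat b\,K_\tau,\qquad\text{where } \hat j=-c_0(-i\tau)^{1/6}\hat b .$$
Differentiating in $s$, and evaluating at $s=0$, we obtain
$$\hat w_s=\mathfrak m_\tau\hat h+(i\tau)^{-1/6}K'_\tau\,\hat b,\qquad (i\tau)^{1/6}\hat\gamma=\hat b+\hat g, \tag{18}$$
where $\hat g=-c_0^{-1}(-i\tau)^{-1/6}\int K_\tau'\hat h\,ds$.

The functions $|\tau|^{-1/6}K'_\tau$ are $L^2$-normalized dilates of $K'_{\pm1}$, so they satisfy the hypothesis of (T1). Thus $g\in L^2$ and $\|g\|_{L^r}\le C\|h\|_{L^rL^2}$. The first identity in (18) shows that $b\in L^2$.

*Step 3: supports.* By the Paley–Wiener theorem, multipliers that are bounded holomorphic functions of $i\tau$ in the right half-plane preserve support in $t\ge0$. Apply $(i\tau)^{1/6}(1+i\mu\tau)^{-1}$ to $\gamma$ and let $\mu\downarrow0$. This shows that $b+g$ is supported in $t\ge0$.

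In the same way, apply $(\mu-i\tau)^{-1/6}(1-i\mu\tau)^{-1}$ to $j$. The result is supported in $t\le0$ and converges to $-c_0b$ in $L^2$. So $b$ is supported in $t\le0$.

Hence $b=-\mathbf 1_{t<0}\,g$, and $\|b\|_{L^r}\le C\|h\|_{L^rL^2}$. The lemma follows from (18) and (T1). ∎

### 4.2. The operator $\mathcal L$

**Lemma 6.** (a) Let $Z>z_*$. Suppose that on $z>Z$ we have $\theta,w\in Y_2$, $\mathcal L\theta\in Y$ and $\theta|_{t=0}=0$. Then $\zeta\theta\in X_0$ for every smooth $\zeta(z)$ that vanishes near $[0,Z]$ and equals $1$ near infinity.

(b) Let $\theta=\int_0^zf'w$ vanish on $\Sigma_0\cup\Sigma_1$. Suppose that $\theta$, $w$ and $\mathbf 1_{z<z_*+2}\,w_z$ lie in $Y_2$, and that $\mathcal L\theta\in Y$. Then $\theta\in X_0$.

*Proof.* We localize in time to intervals of bounded length, none of which contains both $0$ and $T$. Since $\mathcal L$ is autonomous, the local estimates below are uniform and can be summed in $Y_r$. All cutoffs in $z$ are constant near $0$, $z_*$ and $\infty$. Their commutators with $\mathcal L$ are then $O(|\theta|+|w|)$.

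(a) Put $s=\int_{z_*}^z\sqrt{f'}$. Then $w_z=\theta_{ss}+O(1)\theta_s$ and $fw=(s+O(1))\theta_s$. Let $v$ be a cutoff of $\langle s\rangle^m\theta$, extended by zero to $s\in\mathbb R$. It has zero initial value, and
$$|v_t-v_{ss}-sv_s|\le C\langle s\rangle^m(|\mathcal L\theta|+|\theta|+|w|).$$
Measure $t$ from the start of the time interval. The substitution $v=\vartheta(e^{2t}/2,e^ts)$ turns the operator on the left into $e^{2t}$ times the heat operator. The $L^2$ theory gives $v\in L^\infty H^1$. For a smaller cutoff the right side is therefore in $L^qL^2$, and (T1) gives $v_{ss}\in L^qL^2$. The equation then controls $\theta_t-fw$.

(b) By (a), only $z\le z_*+1$ remains. Suppose that $\theta,w\in Y_r$ with $2\le r\le q$. We claim that $w_z$, and hence $\theta_t-fw$, lies in $Y_r$.

On an interval $(0,z_*-\mu)$, the operator $-\partial_z|f'|^{-1}\partial_z$ with Dirichlet conditions is nonnegative and self-adjoint, being defined by the closed form $\int\theta_z^2/|f'|$. A cutoff of $\theta$ lies in its domain for almost every $t$. So (T1) applies, with time reversed.

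Near $z_*$, use the smooth increasing coordinate $s$ defined by $ss_z^2=f'$ and $s(z_*)=0$. With $\tilde w=\theta_s/s=s_zw$ we have $w_z=\tilde w_s+O(|\tilde w|)$. So Lemma 5 applies to a cutoff of $\theta$. Near $t=T$, first replace $(t,s)$ by $(T-t,-s)$. Together with (a), this proves the claim.

By the equation and Lemma 3 with $r=2$, we have $\theta,w\in Y_4$. The claim and Lemma 3 with $r=4$ then give $\theta,w\in Y_q$. The claim with $r=q$ finishes the proof. ∎

## 5. The scalar forward-backward equation

Let $\mathcal H=L^2(\mathbb R_+;\rho^{-1}dz)$ and $\mathcal V=\{\Omega:\Omega,\Omega_z\in\mathcal H\}$. Constants belong to $\mathcal V$. Given $k\in L^2(0,T;L^2(\rho\,dz))$, a *weak solution* is a function $\Omega\in L^2(0,T;\mathcal V)$ such that
$$\frac d{dt}\int\frac{f'\Omega\varphi}{\rho}=-\int\Big(\frac{\Omega_z}\rho+k\Big)\varphi_z\qquad\text{for all }\varphi\in\mathcal V. \tag{19}$$
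This is equivalent to (15) for $V=\int_0^zf'\Omega/\rho$, as one sees by integrating by parts against compactly supported $\varphi$.

Apply (T3) near $z_*$, and the usual parabolic trace theorem where $f'$ has one sign. This gives $\Omega\in C_tL^2(|f'|\rho^{-1}dz)$ and the energy identity
$$\tfrac12e'(t)=-\|\Omega_z\|^2_{\mathcal H}-\int k\Omega_z,\qquad e(t):=\int\frac{f'\Omega^2}\rho . \tag{20}$$
Taking $\varphi=1$ in (19) shows that the *flux*
$$\Pi(\Omega)=\int_0^\infty\frac{f'\Omega}\rho=V(t,\infty)$$
does not depend on $t$. By (8) and (9),
$$\|\Omega\|_{\mathcal V}\le C\big(\|\Omega_z\|_{\mathcal H}+|\Pi(\Omega)|\big). \tag{21}$$

**Lemma 7.** (a) Let $T<\infty$. For every $k$ and all inflow data in $L^2(|f'|\rho^{-1}dz)$ there is a unique weak solution. It depends continuously on $k$ and the data.

(b) Let $T=\infty$. For every $k$ there is a weak solution with $\Omega|_{\Sigma_0}=0$ and $\Pi(\Omega)=0$.

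*Proof.* (a) Integrating (20) bounds $\Omega_z$ and the outflow traces. The traces at $t=0$ bound $\Pi$, and (21) bounds $\Omega$. This gives uniqueness and continuity.

For existence, add $\mu\int\Omega\varphi/\rho$ to the left side of (19), with $\mu>0$. Apply (T2) with test functions in $C^1([0,T];\mathcal V)$ that vanish on the outflow boundary. The quadratic form is
$$\iint\frac{\varphi_z^2+\mu\varphi^2}\rho+\frac12\int_{\Sigma_0\cup\Sigma_1}\frac{|f'|\varphi^2}\rho,$$
so there is a solution, and it attains the data by Green's formula. The energy identity bounds $\Omega_z$, $\sqrt\mu\,\Omega$ and the traces, uniformly in $\mu$. Since now $\Pi'=-\mu\int\Omega/\rho$, the flux is uniformly bounded too. By (21) we may let $\mu\to0$.

(b) Suppose first that $k=0$ for $t>T_0$. Let $\Omega$ be the solution on $(0,T_1)$ with zero inflow data, where $T_1>T_0$. By (20), $\|\Omega_z\|_{L^2\mathcal H}\le\|k\|$, and $e(t)\ge e(T_1)\ge0$ for $t>T_0$. For such $t$, (8) and (9) give
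$$0\le e(t)\le-\varepsilon^{-1}\Omega(t,0)^2+C|\Omega(t,0)|\,\|\Omega_z\|_{\mathcal H}+C\|\Omega_z\|_{\mathcal H}^2 .$$
So $|\Omega(t,0)|\le C\|\Omega_z(t)\|_{\mathcal H}$, and therefore $|\Pi|\le C\|\Omega_z(t)\|_{\mathcal H}$. Integration in time gives $(T_1-T_0)\Pi^2\le C\|k\|^2$.

A weak limit as $T_1\to\infty$ thus has zero flux. By (21) it satisfies $\|\Omega\|_{L^2\mathcal V}\le C\|k\|$, with $C$ independent of $T_0$. For general $k$, truncate in time and take another weak limit. ∎

The next lemma passes between $\Omega$ and $\theta$. Call inflow data for $\Omega$ *simple* if they vanish on $\Sigma_1$, are smooth on $\Sigma_0$, and are constant for large $z$.

**Lemma 8.** (a) Let $h\in Y$ vanish for large $z$, and let $\Omega$ be a weak solution with $k=e^tNh/G$ and simple data. If $\Pi(\Omega)=0$, then $\theta=e^{-t}GV/N$ lies in $X$ and $\mathcal L\theta=h$. If $T<\infty$, then $\Omega$ is continuous on the closed half-strip, whatever its flux.

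(b) Let $\theta\in X$ satisfy $\mathcal L\theta=0$, with $N\theta(0,z)=cf''(z)$ for large $z$. Then $\Omega$ is a weak solution with $k=0$ on bounded time intervals, and $\Pi(\Omega)=0$.

*Proof.* (a) If $\Pi=0$, then (9) gives $V,V_z\in L^2L^2(\rho\,dz)$. Since $\rho=EG^2$ and $G'/G$ is bounded, we get $\theta,w\in Y_2$. Also $w_z\in Y_2$ on bounded sets of $z$.

The trace of $\theta$ on $\Sigma_1$ vanishes. By (8), its trace on $\Sigma_0$ is a multiple of $f''/N$ for large $z$, so it lies in $D_0$. Subtract an extension of this trace and apply Lemma 6(b). Continuity follows from Lemma 3. If $\Pi\ne0$ and $T<\infty$, first subtract from $\Omega$ a time-independent function in $C_c^\infty(z_*,\infty)$ with the same flux.

(b) We only need integrability at infinity. The function $f''/G$ solves the homogeneous equation for $V$, with $\Omega=-1$. Take $Z$ large and $\zeta$ as in Lemma 6(a). Then $\tilde V=\zeta(V-cf''/G)$ solves
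$$\tilde V_t-\rho^{-1}(\rho\tilde V_z/f')_z=\tilde k\qquad(z>Z)$$
with zero initial and boundary values, where $\tilde k\in L^2$ vanishes for large $z$.

The spatial operator is self-adjoint on $L^2((Z,\infty);\rho\,dz)$. So this problem has a solution $V^\sharp$ with $V^\sharp,V^\sharp_z,V^\sharp_t\in L^2L^2(\rho\,dz)$. The difference $v=e^{-t}G(\tilde V-V^\sharp)/N$ lies in $L^2H^1_0(Z,\infty)$ and solves $\mathcal Lv=0$, $v(0)=0$.

Test this equation with $\zeta_1(z/K)^2v$, where $\zeta_1$ is a bump function equal to $1$ near $0$. The product $f\,\partial_z[\zeta_1(z/K)]$ is bounded uniformly in $K$. Letting $K\to\infty$ gives $\|v(t)\|_2^2\le C\int_0^t\|v\|_2^2$, so $v=0$. Hence $\Omega\in L^2\mathcal V$ and $V(t,\infty)=0$. ∎

For $T<\infty$, let $R$ be the weak solution with $k=0$, $R=1$ on $\Sigma_0$, and $R=0$ on $\Sigma_1$.

**Lemma 9.** Let $T<\infty$, and let $\Omega$ be a weak solution with $k=0$ and simple data.

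(a) Every connected component of $\{\Omega>0\}$ or $\{\Omega<0\}$ in the closed half-strip meets $\Sigma_0$.

(b) $\Pi(R)>0$.

(c) Suppose that $\Omega(0,z)\le0$ for $z_*\le z<z_0$ and $\Omega(0,z)\ge0$ for $z\ge z_0$, where $z_*\le z_0\le\infty$. Then either $\Omega(T,\cdot)\ge0$ everywhere, or $\Omega(0,\cdot)\le0$ on $[0,z_*]$.

*Proof.* (a) Suppose that a component $\mathcal O$ of $\{\Omega>0\}$ misses $\Sigma_0$, and put $v=\Omega\mathbf 1_{\mathcal O}$. Time mollifications $\Omega^\delta$ are again solutions on interior time intervals. They converge locally uniformly and in $L^2\mathcal V$.

Fix $\mu>0$ and a compactly supported cutoff $\zeta(z)$. For small $\delta$, the function $\zeta\mathbf 1_{\mathcal O}(\Omega^\delta-\mu)_+$ vanishes near the relative boundary of $\mathcal O$, so it is an admissible test function. Let $\delta\to0$, then $\mu\to0$, and remove the cutoff. We obtain
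$$\frac12\Big[\int\frac{f'v^2}\rho\Big]_0^t+\int_0^t\|v_z\|_{\mathcal H}^2=0\qquad(0\le t\le T).$$
For $t=T$ the bracket is nonnegative, because $v$ vanishes on $\Sigma_0\cup\Sigma_1$. So $v$ depends only on $t$, and $v(0)=0$. The same identity and (8) now give $v=0$, a contradiction. The argument applies equally to $-\Omega$.

(b) By (a), $R\ge0$. The strong parabolic maximum principle in $z>z_*$ gives $R(T,z)>0$ there. Now evaluate the flux at $t=T$.

(c) Suppose that $\Omega(T,z_1)<0$ and $\Omega(0,z_2)>0$ with $z_2\le z_*$. By (a), a path in $\{\Omega<0\}$ joins $(T,z_1)$ to a point $(0,z_3)\in\Sigma_0$, and a path in $\{\Omega>0\}$ joins $(0,z_2)$ to a point $(0,z_4)\in\Sigma_0$. The sign assumption forces $z_2<z_3<z_4$. So the endpoints of the two paths alternate along the boundary of a rectangle containing both. The paths must then intersect, which is impossible. ∎

## 6. The linear problem

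**Proposition 10.** Let $h\in Y$, $\theta^0\in D_0$ and $\theta^1\in D_1$.

(a) If $T<\infty$, there is a unique $(\theta,c)\in X\times\mathbb R$ with
$$\mathcal L\theta=h,\qquad \theta|_{\Sigma_0}=\theta^0+cf''/N,\qquad \theta|_{\Sigma_1}=\theta^1 .$$

(b) If $T=\infty$, there is a unique $\theta\in X$ with $\mathcal L\theta=h$ and $\theta|_{\Sigma_0}=\theta^0$.

*Proof.* Using $\mathsf E$, we may assume that $\theta^0$ and $\theta^1$ vanish.

*Reduction to $h$ vanishing for large $z$.* Write $\mathcal L=\partial_t+\mathcal S$. For $v\in C_c^\infty(Z,\infty)$, (14) and integration by parts give
$$\int z^{2m}v\,(\mathcal S-1)v=\int z^{2m}\Big(\frac{v_z^2}{f'}+\big(m-\tfrac12+2\beta+o(1)\big)v^2\Big)\qquad(Z\to\infty).$$
Since $m\ge1$ and $\beta>-\frac14$, this form is coercive for large $Z$. Apply (T2) to the equation $v_t+(\mathcal S-1)v=e^th$, with test functions in $C_c^\infty([0,T)\times(Z,\infty))$. Then $\theta=e^{-t}v$ solves $\mathcal L\theta=h$ on $z>Z$, with zero initial value and $\theta,w\in Y_2$. By Lemma 6(a), a cutoff of it lies in $X_0$. We subtract this cutoff.

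(a) Let $\Omega^h$ be the weak solution with source $k=e^tNh/G$ and zero inflow data. By Lemma 9(b) we may put
$$c=\Pi(\Omega^h)/\Pi(R),\qquad \Omega=\Omega^h-cR .$$
Then $\Pi(\Omega)=0$, so $\theta\in X$ by Lemma 8(a). We have $V=0$ on $\Sigma_1$, and (8) gives $V=cf''/G$ on $\Sigma_0$. This proves existence.

If $h=0$, then Lemmas 8(b) and 7(a) give $\Omega=-cR$ and $\Pi(\Omega)=0$. So $c=0$ and $\theta=0$.

(b) Existence follows from Lemmas 7(b) and 8(a). For uniqueness, let $\theta\in X_0$ satisfy $\mathcal L\theta=0$. By Lemma 8(b) and (20), $e$ is nonincreasing and $e(0)\le0$. On the other hand,
$$e(t)\ge-\int_0^{z_*}|f'|\,\Omega^2/\rho ,$$
and the right side is integrable over $(0,\infty)$ because $\theta\in X$. So $e\equiv0$ and $\Omega_z=0$. By (21), $\Omega=0$. ∎

By the closed graph theorem the solution operators are bounded. In particular, in both cases,
$$\|\theta\|_X\le C\big(\|\mathcal L\theta\|_Y+\|\theta|_{\Sigma_0}\|_{D_0}+\|\theta|_{\Sigma_1}\|_{D_1}\big). \tag{22}$$

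The cutoff in (3) creates one more possible source of resonance: the displacement of the point $\Lambda(0)$ feeds back into the inflow data. By (13), the linearized displacement is
$$\lambda[\theta]=\dot\xi(0,z_*).$$
Put $M(z)=-\int_{z_*}^z\chi'f'$. This function is nondecreasing, vanishes near $z_*$, and is constant for large $z$. The next result shows that the feedback has a favourable sign at every length.

**Proposition 11.** Let $T<\infty$. Let $\theta_M$ be the solution in Proposition 10(a) with $h=0$, $\theta^0=-Mf''/N$ and $\theta^1=0$. Then $\lambda[\theta_M]\ge0$.

*Proof. Step 1.* Fix any $\varepsilon\in(0,\varepsilon_0]$. We show that the corresponding $\Omega$ satisfies $\Omega(0,\cdot)\le0$ on $[0,z_*]$.

On $(z_*,\infty)$ use the increasing coordinate $\sigma=G/f''$, for which $\sigma_z=\sigma^2f'/\rho$. On $\Sigma_0$ we have $V=(c-M)/\sigma$, and so
$$\Omega=\sigma^2V_\sigma=S-c,\qquad S:=M-\sigma M_\sigma .$$
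Let $\Omega^S$ be the weak solution with $k=0$, equal to $S$ on $\Sigma_0$ and to $0$ on $\Sigma_1$. By Lemma 8(b),
$$\Omega=\Omega^S-cR,\qquad c=\Pi(\Omega^S)/\Pi(R).$$

The function $M_\sigma\ge0$ is a uniform limit of finite sums of smooth nonnegative unimodal bumps, with supports in a fixed compact subset of $(\sigma(z_*),\infty)$. By linearity and Lemma 7(a), we may assume that $M_\sigma$ is one such bump. Since $S_\sigma=-\sigma M_{\sigma\sigma}$, the function $S$ starts at $0$, is first nonincreasing, and is then nondecreasing. Hence Lemma 9(c) applies to $\Omega^S-c'R$ for every $c'\ge0$.

Take $c'=0$. Since $\int_{z_*}^\infty f'S/\rho=[-M/\sigma]_{z_*}^\infty=0$,
$$\Pi(\Omega^S)=\int_0^{z_*}\frac{f'\,\Omega^S(0,z)}\rho\,dz=\int_{z_*}^\infty\frac{f'\,\Omega^S(T,z)}\rho\,dz .$$
In either alternative of Lemma 9(c), one of these integrals is nonnegative. So $c\ge0$.

Now take $c'>c$. Then $\Omega^S-c'R$ has negative flux, so it is negative somewhere on $t=T$. By Lemma 9(c) it is nonpositive on $\{0\}\times[0,z_*]$. Letting $c'\downarrow c$ completes the step.

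*Step 2.* We work at $t=0$. Since $V_z=f'\Omega/\rho$ and $V=0$ at the wall, Step 1 shows that $N\theta_M/G_\varepsilon$ is nonnegative and nondecreasing on $(0,z_*)$. The function $\theta_M$ does not depend on $\varepsilon$. So $V_0=N\theta_M/G_0$ has the same two properties.

Let $\phi$ be given by (13). Then $\phi(0)=\phi'(0)=0$, $\phi'(z_*)=-f''(z_*)\lambda[\theta_M]$, and
$$f'\phi'-f''\phi=V_0\,(f'p-f''\Phi_0). \tag{23}$$
Thus $(\phi/f')'=V_0(\Phi_0/f')'$. Both quotients tend to $0$ at the wall, and $(\Phi_0/f')'=G_0/f'^2>0$. Since $V_0$ is nondecreasing, integration gives $\phi/f'\le V_0\Phi_0/f'$. That is, $\phi\ge V_0\Phi_0$ on $(0,z_*)$.

On $(z_\circ,z_*)$ we have $f'<0<f''$, so (23) yields $\phi'\le V_0p\le0$. Hence $\phi'(z_*)\le0$, which is the assertion. ∎

## 7. Proofs of the theorems

Differentiating (12) $j\ge1$ times in $t$ gives, for sufficiently regular $\theta$,
$$\mathcal N'(\theta)\,\partial_t^j\theta=\mathcal R_j . \tag{24}$$
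Each term of $\mathcal R_j$ is a bounded smooth function of $(z,\theta,w)$ times a product of at least two factors $\partial_t^i\theta$, $\partial_t^iw$, $\partial_t^iw_z$ with $i<j$. At most one factor is of the last type. For small $\theta\in X$, (22) remains true with $\mathcal N'(\theta)$ in place of $\mathcal L$.

**Lemma 12.** If $\theta\in X$ is small and $\mathcal N(\theta)=0$, then $\theta,w\in C^\infty((0,T)\times[0,\infty))$.

*Proof.* For $z>z_*$ the equation is quasilinear parabolic, and $\theta,\theta_z$ are Hölder continuous. So $\theta$ is smooth there by Schauder theory.

Consider cutoffs $\zeta=\zeta_1(t)\zeta_2(z)$, where $\zeta_1\in C_c^\infty(0,T)$ and $\zeta_2\in C_c^\infty[0,\infty)$ equals $1$ on $[0,z_*+1]$. Assume inductively that $\zeta\partial_t^i\theta\in X$ for all $i\le j$ and all such $\zeta$.

Let $v$ be a time difference quotient of $\partial_t^j\theta$. If $j\ge1$, then (24) and (16) bound $\zeta\mathcal N'(\theta)v$ in $Y$, uniformly in the step. If $j=0$, then $v$ is annihilated by the average of $\mathcal N'$ over the segment joining $\theta$ to its translate. This operator is also a small perturbation of $\mathcal L$.

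In either case the commutator with $\zeta$ consists of $\zeta_tv$ and of terms supported where $\theta$ is already smooth. The term $\zeta_tv$ is bounded in $Y$ by the induction hypothesis. So (22) bounds $\zeta v$ in $X$, and $\zeta\partial_t^{j+1}\theta\in X$.

Thus $\theta$ and $w$ are smooth in $t$ with values in $H^1_{\rm loc}[0,\infty)$. Solving (12) for $w_z$ and using $\theta_z=f'w$ gives all $z$-derivatives. ∎

We now express the data in the new coordinates. Put
$$F^0=f+\gamma+\int_{z_*}^\eta(g_0+\kappa\chi f''),\qquad F^1=f+\int_0^\eta g_1 .$$

**Lemma 13.** For small $(g_0,\gamma,\kappa)$, system (10) with $F=F^0$ has a unique small solution $(\xi^0,\theta^0)$ on $[z_*,\infty)$. For small $g_1$, the same holds for $F^1$ on $[0,z_*]$, and $\xi^1(0)=0$. The quantities $\theta^0\in D_0$, $\theta^1\in D_1$ and $\xi^0(z_*)$ are $C^1$ functions of the parameters. At the origin, their derivatives in the direction $(\gamma,\kappa)$ are
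$$\dot\theta^0=-(\gamma+\kappa M)f''/N,\qquad \dot\xi^0(z_*)=-\kappa. \tag{25}$$

*Proof.* Let $\mathcal E$ be the space of bounded functions on $[z_*,\infty)$ with derivative in $H^1_m$. For small $\xi$, the composition $(g,\xi)\mapsto g(z+\xi)$ is continuous from $H^2_m\times\mathcal E$ to $H^2_m$. This follows from the chain rule and the density of smooth compactly supported $g$. Hence the composition is $C^1$ on $H^3_m\times\mathcal E$.

The difference of the two sides of (10) is therefore a $C^1$ map of the parameters and of $(\xi,\theta)\in\mathcal E\times H^2_m$, with values in $\mathcal E\times H^2_m$. Its derivative in $(\xi,\theta)$ at the origin is the matrix (17). This matrix is invertible on $\mathcal E\times H^2_m$, because $a$, $f''$ and $f'-1$ decay exponentially with all their derivatives. So the implicit function theorem applies.

Near $z_*$ the function $a$ is a nonzero constant, and (11) gives
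$$w=a^{-1}\big((1+\theta)(1+\xi_z)-1\big)\in H^1 .$$
So $\theta^0$ is a $C^1$ function with values in $D_0$.

For $F^1$, extend $f$ and $g_1$ slightly to $\eta<0$ and argue in the same way in $H^2(0,z_*)^2$. Since $g_1(0)=0$, pointwise uniqueness gives $\xi^1(0)=\theta^1(0)=0$.

Finally, let $\phi=\gamma+\kappa\int_{z_*}^z\chi f''$. The linearization of (10) is $\phi+f'\dot\xi=a\dot\theta$ and $\phi'+f''\dot\xi=f'\dot\theta$. At $z_*$ the second equation gives $\dot\xi=-\kappa$. Eliminating $\dot\xi$ and integrating by parts gives $N\dot\theta=f'\phi'-f''\phi=-(\gamma+\kappa M)f''$. ∎

**Proof of Theorem A.** For $F$ close to $f$, we claim that (3) holds if and only if, for some small $\gamma$,
$$\theta|_{\Sigma_0}=\theta^0,\qquad \theta|_{\Sigma_1}=\theta^1,\qquad \int_0^{z_*}(J-1)(0,z)\,dz=\xi^0(z_*). \tag{26}$$
Suppose (3) holds. Then $F(0,\cdot)=F^0$ on $[\Lambda(0),\infty)$ for some $\gamma$, and evaluation at $\Lambda(0)$ gives $|\kappa|+|\gamma|\le C(\|F-f\|_*+\|g_0\|)$. Pointwise uniqueness in (10) then gives (26). Conversely, (26) and (11) imply $\xi=\xi^0$ on $\Sigma_0$ and $\xi=\xi^1$ on $\Sigma_1$, and this gives (3).

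Write $\theta=\tilde\theta+\mathsf E(\theta^0,\theta^1)$ with $\tilde\theta\in X_0$. By Lemmas 4 and 12, the problem is equivalent to
$$\mathcal N(\theta)=0,\qquad \int_0^{z_*}(J-1)(0,z)\,dz-\xi^0(z_*)=0 .$$
The unknown is $(\tilde\theta,\gamma,\kappa)\in X_0\times\mathbb R^2$. The left sides define a $C^1$ map into $Y\times\mathbb R$. By (25), its derivative with respect to the unknown at the origin is
$$(\tilde\theta,\gamma,\kappa)\longmapsto(\mathcal L\theta,\ \lambda[\theta]+\kappa),\qquad \theta=\tilde\theta+\mathsf E\big(-(\gamma+\kappa M)f''/N,\,0\big).$$

We show that this map is bijective. Let $(h,b)\in Y\times\mathbb R$, and let $\theta_h$ be the solution in Proposition 10(a) with source $h$ and $\theta^0=\theta^1=0$. For each $\kappa$, the equation $\mathcal L\theta=h$ determines $\gamma$ and gives $\theta=\theta_h+\kappa\theta_M$. The remaining equation is
$$(1+\lambda[\theta_M])\,\kappa=b-\lambda[\theta_h].$$
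By Proposition 11, the coefficient on the left is at least $1$, for every $T$.

The implicit function theorem now gives a unique small solution, which is a $C^1$ function of $(g_0,g_1)$. Lemmas 4 and 12 give existence, uniqueness, smoothness and the estimate. By (16), $\theta$ and $\xi$ are Lipschitz functions of the data in the supremum norm. By (10) and the boundedness of $F_\eta$ and $F_{\eta\eta}$, the same holds for $F$, $F_\eta$ and $\Lambda=z_*+\xi(\cdot,z_*)$. ∎

**Proof of Theorem B.** Take $\kappa=0$ in Lemma 13. The boundary condition says that $F(0,\cdot)$ is a translate of $F^0$ on the inflow boundary. By pointwise uniqueness in (10), this implies $\theta|_{\Sigma_0}=\theta^0$. Conversely, if $\theta|_{\Sigma_0}=\theta^0$, then (11) shows that $\xi(0,\cdot)-\xi^0$ is constant on $[z_*,\infty)$, and the boundary condition follows.

So we must solve $\mathcal N(\tilde\theta+\mathsf E\theta^0)=0$ for $\tilde\theta\in X_0$. By Proposition 10(b), $\mathcal L:X_0\to Y$ is an isomorphism. The implicit function theorem and Lemmas 4 and 12 finish the proof as before. The decay rate is $e^{-t}=x^{-1/(2-\beta)}$. ∎

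## 8. Higher-order estimates

When the solution is more regular, as is assumed in [9], its tangential derivatives can also be estimated at every length. We state this in the coordinates (10).

**Proposition 14.** Let $k\ge1$, and let $\theta$ represent a solution given by Theorem A. Assume that $\partial_t^j\theta\in X$ for $j\le k$, and that
$$\mathcal D:=\|g_0\|_{H^{3k+3}_{m+k}}+\|g_1\|_{H^{3k+3}}\le1 .$$
Then $\sum_{j\le k}\|\partial_t^j\theta\|_X\le C_k\mathcal D$.

*Proof.* By Theorem A and its proof, $|\gamma|+|\kappa|+\|\theta\|_X\le C\mathcal D$. We claim that, for $j\le k$, the inflow traces of $\partial_t^j\theta$ and $\partial_t^jw$ are $O(\mathcal D)$ in $H^{3(k-j)+1}_{m+k-j}$. For $j=0$ this follows by differentiating (10) and (11) in $z$.

Suppose the claim holds up to some $j<k$. Equation (12), differentiated $j$ times in $t$, bounds the traces of $\partial_t^{j+1}\theta$ in $H^{3(k-j)}_{m+k-j-1}$. The quotient $\partial_t^{j+1}w=\partial_z\partial_t^{j+1}\theta/f'$ is bounded by (16), so its numerator vanishes at the zeros of $f'$. Hardy's inequality then bounds the traces of this quotient in $H^{3(k-j)-2}_{m+k-j-1}$. This proves the claim.

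Now apply (22), with $\mathcal N'(\theta)$ in place of $\mathcal L$, to (24). By (16) and induction on $j$, we have $\|\mathcal R_j\|_Y\le C\mathcal D$. Hence $\|\partial_t^j\theta\|_X\le C\mathcal D$. ∎

## References

1. M. S. Baouendi, P. Grisvard, *Sur une équation d'évolution changeant de type*, J. Funct. Anal. 2 (1968), 352–367.
2. J. Bergh, J. Löfström, *Interpolation Spaces*, Springer, 1976.
3. A.-L. Dalibard, F. Marbach, J. Rax, *Linear and Nonlinear Parabolic Forward-Backward Problems*, Mem. Eur. Math. Soc. 25 (2026); arXiv:2203.11067.
4. L. de Simon, *Un'applicazione della teoria degli integrali singolari allo studio delle equazioni differenziali lineari astratte del primo ordine*, Rend. Sem. Mat. Univ. Padova 34 (1964), 205–223.
5. G. I. Eskin, *Boundary Value Problems for Elliptic Pseudodifferential Equations*, AMS, 1981.
6. C. Gao, C. Zhao, *Sharp asymptotic behavior of the steady pressure-free Prandtl system*, arXiv:2504.11870.
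7. S. P. Hastings, *Reversed flow solutions of the Falkner–Skan equation*, SIAM J. Appl. Math. 22 (1972), 329–334.
8. S. Iyer, *On global-in-x stability of Blasius profiles*, Arch. Ration. Mech. Anal. 237 (2020).
9. S. Iyer, N. Masmoudi, *Reversal in the stationary Prandtl equations*, arXiv:2203.02845.
10. S. Iyer, N. Masmoudi, *Higher regularity theory for a mixed-type parabolic equation*, arXiv:2212.08735.
11. O. A. Ladyženskaja, V. A. Solonnikov, N. N. Ural'ceva, *Linear and Quasi-linear Equations of Parabolic Type*, AMS, 1968.
12. J.-L. Lions, *Équations différentielles opérationnelles et problèmes aux limites*, Springer, 1961.
13. J. Serrin, *Asymptotic behaviour of velocity profiles in the Prandtl boundary layer theory*, Proc. Roy. Soc. London A 299 (1967), 491–507.
14. K. Stewartson, *Further solutions of the Falkner–Skan equation*, Proc. Cambridge Philos. Soc. 50 (1954), 454–465.
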